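\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calO}{\mathcal{O}}

\begin{document}
\title{Integrable systems and Poisson morphisms without quantization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A quantization of an integrable system is a deformation of an algebra
morphism. It is shown that such a deformation need not exist, whatever
star product and whatever quantum corrections one chooses.

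The first example is an explicit pair of commuting polynomials on
$\R^4$. It comes with a Poisson morphism between polynomial algebras in
two variables that cannot be quantized. The second example is a geodesic
flow on the sphere with a cubic integral. Its Laplacian, with arbitrary
lower order terms added, commutes with no differential operators other
than its own polynomials.

The second example rests on a rigidity theorem. On an open dense set, a
quantum integrable metric on a surface is locally either real analytic
or of Liouville type.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper, we show that a classical integrable system need not have
a quantization. An integrable system $f_1,\dots,f_n$ on a symplectic
manifold $M$ is a morphism of Poisson algebras
\[
\C[f_1,\dots,f_n]\longrightarrow C^\infty(M).
\]
To quantize it is to deform this morphism: one asks for a star product
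on $M$ and for commuting series $F_i=f_i+O(\hbar)$. Deformations of an
algebra morphism are governed by the Gerstenhaber-Schack complex
\cite{gs}, with the $L_\infty$-structure of Borisov \cite{borisov} and of
Fr\'egier, Markl and Yau \cite{fmy}. By Kontsevich's theorem
\cite{kontsevich}, a Poisson structure on a manifold or on an affine
space can always be quantized. The question is whether an arrow between
two such algebras can be quantized with them.

Whether classical integrability implies quantum integrability is an old
problem. A prescribed quantization rule can destroy commutativity
\cite{carter,dv}, but Hietarinta \cite{hietarinta} found in many examples
that corrections of order $\hbar^2$ restore it. Matveev and Topalov
\cite{mt} quantized the quadratic integrals that come from geodesic
equivalence. For the general problem, obstruction classes were defined by
Garay and van Straten \cite{gvs}, who proved that they vanish under
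certain conditions, and by Sharygin and Talalaev \cite{st}. Obstructions
for other Poisson morphisms were studied by Bordemann \cite{bordemann}.
Willwacher \cite{willwacher} showed that evaluation at a zero of a
Poisson structure need not deform to a character of Kontsevich's star
product. To our knowledge, no integrable system was known for which all
star products and all corrections fail.

Our first example is the system
\[
f=(x^3+x^2y-xy^2)\,p_x+5y^3p_y,\qquad g=x^8(x+3y)\,p_x^3
\]
on $\R^4$. It has no quantization near the origin, not even in formal
power series (Theorem \ref{thm:poly}). The same computation gives a
Poisson morphism between two polynomial algebras in two variables that
does not lift to any pair of quantizations of its source and target
(Theorem \ref{thm:morphism}). In particular, its $L_\infty$-deformation
complex is not formal (Corollary \ref{cor:formal}).

The second example is Riemannian and has compact level sets. There are
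smooth metrics on $S^2$, arbitrarily close to the round one, whose
geodesic flow has a cubic integral and cannot be quantized with any star
product. Moreover, if $P$ is the Laplacian of such a metric plus
arbitrary lower order terms, then every differential operator commuting
with $P$ is a polynomial in $P$ (Theorem \ref{thm:sphere}).

Here is the idea behind the second example, with details in Sections
\ref{sec:surface} and \ref{sec:sphere}. The classical equation
$\{H,K\}=0$ for a metric $H$ and an integral $K$ can be hyperbolic, and it
has solutions that are nowhere analytic. The quantum equation $[P,D]=0$
has more unknowns, but it is \emph{elliptic} unless $K$ is invariant under
a reflection of the cotangent plane. Quantum integrability therefore
forces analyticity (Theorem \ref{thm:analytic}), except where the
variables separate (Theorem \ref{thm:dichotomy}).

In both examples the obstruction lies on the zero section, where the
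integrals are degenerate. We claim nothing about systems with only
nondegenerate singularities, or about real analytic metrics.

\section{Preliminaries on quantization}
\label{sec:prelim}

In this section, we fix the meaning of quantization and translate it
into equations for differential operators.

Functions and coefficients of operators are smooth and complex valued,
unless said otherwise. On a cotangent bundle with coordinates $(q,\xi)$ we
use the bracket
$\{a,b\}=\pa_\xi a\cdot\pa_qb-\pa_qa\cdot\pa_\xi b$. The \emph{symbol} of
an operator is obtained from its top order part by replacing $\pa_q$ with
$\xi$.

\subsection{Morphisms}
A \emph{quantization} of a Poisson algebra $A$ is an associative
$\C[[\hbar]]$-bilinear product $*$ on $A[[\hbar]]$ such that
\[
a*b\equiv ab \pmod\hbar,\qquad
a*b-b*a\equiv\hbar\{a,b\}\pmod{\hbar^2}.
\]
A \emph{quantization of a Poisson morphism} $\varphi\colon B\to A$
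consists of quantizations of $B$ and $A$ and a morphism of
$\C[[\hbar]]$-algebras between them that reduces to $\varphi$. It is thus
a solution of the Maurer-Cartan equation in the $L_\infty$-deformation
complex of $\varphi$ \cite[Sections 4--6]{fmy}, with a condition on its
first order term. A \emph{star product} is a quantization of
$C^\infty(M)$ given by bidifferential operators.

\begin{definition}
An \emph{integrable system} on a symplectic $4$-manifold is a pair of
real functions $f,g$ with $\{f,g\}=0$ and $df\wedge dg\ne0$ on a dense
set. It is \emph{quantizable near a point} if, on some neighborhood of
this point, there are a star product and series $F\equiv f$, $G\equiv g$
modulo $\hbar$ with $F*G=G*F$.
\end{definition}

No reality or homogeneity condition is imposed on $F$ and $G$.

\begin{lemma}
\label{lem:operators}
Let $(f,g)$ be an integrable system on the cotangent bundle of a surface,
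with $f$ and $g$ homogeneous polynomials in $\xi$ of degrees $d,e\ge1$.
Suppose that it is quantizable near $(q,0)$. Then there are differential
operators $F_n,G_n$ $(n\ge1)$ on a neighborhood of $q$ such that
\begin{equation}
\label{eq:weights}
\sum_{i+j=n}[F_i,G_j]=0\qquad\text{for all }n.
\end{equation}
The operators $F_d$ and $G_e$ have orders $d$ and $e$ and symbols $f$ and
$g$. All other $F_n$ and $G_n$ have order less than $n$.
\end{lemma}

\begin{proof}
On a contractible symplectic manifold, any two star products are
intertwined by a series $1+\hbar T_1+\cdots$ of differential operators
\cite{gr}. So we may use the standard product
\[
a*b=\sum_\alpha\frac{\hbar^{|\alpha|}}{\alpha!}\,
\pa_\xi^\alpha a\;\pa_q^\alpha b .
\]
Taylor expansion in $\xi$ at $\xi=0$ respects this product, and the
substitution $\xi\mapsto\hbar\pa_q$ turns it into composition. Give $\xi$
and $\hbar$ weight $1$. The weight $n$ part of $F$ becomes $\hbar^nF_n$,
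with $F_n$ of order at most $n$. The order $n$ part of $F_n$ is the degree
$n$ part of $f$. The same holds for $G$, and \eqref{eq:weights} is the
weight $n$ part of $F*G=G*F$.
\end{proof}

\section{A polynomial system and a Poisson morphism}
\label{sec:poly}

In this section, we treat the two polynomial examples. Both are reduced
to one statement about ordinary differential operators (Proposition
\ref{prop:key}).

\subsection{Background}
The algebra of differential operators is not isomorphic to the algebra of
symbols as a module over all vector fields; see \cite{lmt}. Here a single
vector field and a single invariant symbol already exhibit an
obstruction. We detect it with the classical semi-invariants of a linear
differential equation \cite{wilczynski}.

\subsection{The examples}
Put
\begin{equation}
\label{eq:fg}
f=(x^3+x^2y-xy^2)\,p_x+5y^3p_y,\qquad g=x^8(x+3y)\,p_x^3 ,
\end{equation}
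and let $X$ be the vector field with symbol $f$. In the coordinates
$(z,y)$, where $z=x/y$, put
\[
v=z(z-2)(z+3),\qquad \theta=v\pa_z,\qquad Y=\theta+5y\pa_y,\qquad
I=\frac{y^6z^8(z+3)}{v^3}.
\]
Then $X=y^2Y$, and $g=y^6z^8(z+3)p_z^3$ is the symbol of $I\theta^3$. We
have $v'(2)=10$ and $v'(-3)=15$, and
\[
\frac{Y(I)}{I}=30+v\Bigl(\frac5z-\frac3{z-2}-\frac2{z+3}\Bigr)=0 .
\]
Thus $I$ and $\theta$ commute with both $Y$ and $y$, so $\{f,g\}=0$. The
homogeneous polynomials $f$ and $g$ have no common factor. Hence they are
independent, and the map $(f,g)\colon\C^4\to\C^2$ is flat.

\begin{theorem}
\label{thm:poly}
The integrable system \eqref{eq:fg} is not quantizable near the origin of
$\R^4$.
\end{theorem}

The proof uses only Taylor series. It therefore also excludes polynomial,
holomorphic and formal quantizations for the Moyal product.

Next, let $\C[a,b]$ have the bracket $\{a,b\}=-30b$, and let $\C[z,p]$
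have the bracket $\{p,z\}=1$. The identity $Y(I)=0$ says that
\[
\varphi\colon\C[a,b]\to\C[z,p],\qquad
\varphi(a)=v\,p,\qquad \varphi(b)=z^8(z+3)\,p^3,
\]
is a Poisson morphism.

\begin{theorem}
\label{thm:morphism}
The Poisson morphism $\varphi$ has no quantization.
\end{theorem}

\begin{corollary}
\label{cor:formal}
The $L_\infty$-deformation complex of the associative algebra morphism
$\varphi$ is not formal.
\end{corollary}

The proofs are given at the end of this section. Let
$\calA=\C[z]((y))$. The substitution $x=yz$ embeds $\C[[x,y]]$ in $\calA$.

\begin{proposition}
\label{prop:key}
Let $\omega\in\calA$, and let $D=\sum_{l=0}^3a_l\pa_z^l$ with
$a_l\in\calA$ and $a_3=y^6z^8(z+3)$. Then $[Y+\omega,D]\neq0$.
\end{proposition}

\begin{proof}
Suppose that the commutator vanishes. We work with coefficients in
$\C(z)((y))$. The operator $E=I^{-1}D$ also commutes with $Y+\omega$.
Write
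\[
E=\theta^3+b_1\theta^2+b_2\theta+b_3=\nabla^3+B_2\nabla+B_3,
\qquad \nabla=\theta+b_1/3 .
\]
Since $[Y,\theta]=0$, the commutator $u=[Y+\omega,\nabla]$ is a function.
The coefficient of $\nabla^2$ in $[Y+\omega,E]$ is $3u$, so $u=0$. It
follows that
\begin{equation}
\label{eq:YB}
Y(B_2)=Y(B_3)=0 .
\end{equation}

For $c\in\{2,-3\}$, let $\calO_c\subset\C(z)((y))$ be the ring of series
whose coefficients are regular at $z=c$. The function $\theta(\phi)$
vanishes at $c$ for every $\phi\in\calO_c$. Hence evaluating coefficients
at $c$ and sending $\theta$ to $s$ defines a ring homomorphism
\[
\chi_c\colon\calO_c[\theta]\to\C((y))[s].
\]
From $v^{l+1}\pa_z^{l+1}=(\theta-lv')\,v^l\pa_z^l$ we get
$\chi_c(v^l\pa_z^l)=\prod_{i<l}(s-iv'(c))$. Now
\[
E=\sum_{l=0}^3e_l\,v^l\pa_z^l,\qquad e_l=a_lv^{3-l}/a_3 .
\]
At $c=2$ the coefficient $a_3$ is a unit, so $e_0,e_1,e_2$ vanish there.
At $c=-3$ it has a simple zero, so $e_0,e_1$ vanish and $e_2$ is regular.
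Therefore $E\in\calO_c[\theta]$ in both cases, and
\begin{equation}
\label{eq:indicial}
\chi_2(E)=s(s-10)(s-20),\qquad
\chi_{-3}(E)=s(s-15)\bigl(s-30+e_2(-3)\bigr).
\end{equation}
In particular, $b_1$, $B_2$ and $B_3$ lie in $\calO_2\cap\calO_{-3}$.

Write $B_i=\sum_jy^j\beta_j(z)$. By \eqref{eq:YB},
$v\beta_j'+5j\beta_j=0$. So $\beta_0$ is constant, and
$\beta_j(2)=\beta_j(-3)=0$ for $j\ne0$. Thus $B_i(2)=B_i(-3)$. Since
\[
\chi_c(E)=\bigl(s+b_1(c)/3\bigr)^3+B_2(c)\bigl(s+b_1(c)/3\bigr)+B_3(c),
\]
the two polynomials in \eqref{eq:indicial} are translates of each other.
But the second has two roots that differ by $15$, and the first does not.
\end{proof}

\begin{lemma}
\label{lem:centralizer}
Over $\C[[x,y]]$, the functions annihilated by $X$ are the constants, and
the vector fields commuting with $X$ are the constant multiples of $X$.
\end{lemma}

\begin{proof}
As $X$ is homogeneous, it suffices to treat homogeneous polynomials, of
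degree $j\ge0$ say. For $\lambda\in\C$, comparison of degrees shows that a
nonzero polynomial solution of $v\phi'+\lambda\phi=0$ is constant, and
then $\lambda=0$. Applied to the function $y^j\phi(z)$, this gives the
first claim.

Let $Z$ commute with $X$, and write $Z(y)=y^j\phi(z)$. Then
$[X,Z](y)=0$ reads $v\phi'+5(j-3)\phi=0$. After subtracting a multiple of
$X$, we may therefore assume that $Z(y)=0$. Then
$Z=y^{j-1}\psi(z)\pa_z$ with $\deg\psi\le j$, and
\[
v\psi'-v'\psi+5(j-1)\psi=0 .
\]
Suppose that $\psi\ne0$, and let $m,m'\ge0$ be its orders of vanishing at
$2$ and $-3$. The equation gives $j-1=2(1-m)=3(1-m')$, so $j=1$. But then
$\psi$ is a multiple of $v$, which contradicts $\deg\psi\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
Suppose that a quantization exists. Take the operators of Lemma
\ref{lem:operators} and expand their coefficients at the origin. Put
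$F=\sum\hbar^nF_n$, $G=\sum\hbar^nG_n$ and $P=F_1=X+w$, where
$w\in\C[[x,y]]$.

By \eqref{eq:weights}, the function $G_1$ commutes with $P$, so it is
constant by Lemma \ref{lem:centralizer}. Next, $G_2$ has order at most $1$
and commutes with $P$, so $G_2=\beta P+\gamma$ with $\beta,\gamma\in\C$.
Replace $G$ by $G-\hbar G_1-\beta\hbar F-\gamma\hbar^2$. Then $G_1=G_2=0$,
the operator $G_3$ still has symbol $g$, and $[P,G_3]=0$.

Over $\calA$ we have $P=y^2(Y+\omega)$ with $\omega=w/y^2$. The
coefficient $5y^3$ of $\pa_y$ in $P$ is a unit. Hence, uniquely,
\[
G_3=\sum_{j=0}^3D_jP^j,\qquad D_j\in\calA[\pa_z],\quad
\operatorname{ord}D_j\le3-j .
\]
The symbol $g$ does not involve the momentum conjugate to $y$, so $D_0$
has symbol $g$. Commutation with $P$ preserves $\calA[\pa_z]$, so
$[P,D_0]=0$. Since $D_0$ commutes with $y$, we get $[Y+\omega,D_0]=0$.
This contradicts Proposition \ref{prop:key}.
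\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:morphism}]
Any quantization of $\C[a,b]$ contains lifts $\hat a,\hat b$ of $a,b$ with
$[\hat a,\hat b]=-30\hbar\hat b$. Indeed, adding $\hbar^n\alpha$ and
$\hbar^n\beta$ to the lifts changes the error in this relation, at order
$\hbar^{n+1}$, by
\[
-30\bigl(b\,\pa_a\alpha+(b\,\pa_b-1)\beta\bigr).
\]
This expression takes every value in $\C[a,b]$, so the error can be
removed order by order. In the same way, any quantization of $\C[z,p]$
contains lifts with $[\hat p,\hat z]=\hbar$. It is thus isomorphic to the
standard one, by an isomorphism that is the identity modulo $\hbar$.

Suppose that $\varphi$ has a quantization. Expand the images of $\hat a$
and $\hat b$ as $\sum\hbar^nF_n$ and $\sum\hbar^nG_n$, as in Lemma
\ref{lem:operators}. All coefficients are polynomials in $z$, and
$F_1=\theta+w$. The first nonzero $G_n$ satisfies $[F_1,G_n]=-30G_n$. If
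it has order $l$ and leading coefficient $\psi$, then
$v\psi'-lv'\psi=-30\psi$. So $\psi$ vanishes at $z=2$ to order $l-3$, which
forces $l\ge3$. Hence $n=3$. Then $D=y^6G_3$ commutes with $Y+w$, contrary
to Proposition \ref{prop:key}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:formal}]
Quantize $\C[a,b]$ by the single relation
$[\hat a,\hat b]=-30\hbar\hat b$, and $\C[z,p]$ by the Moyal product. The
Moyal commutator has no term of order $\hbar^2$, so $\varphi(a)$ and
$\varphi(b)$ satisfy this relation modulo $\hbar^3$. We obtain a
deformation of $\varphi$ modulo $\hbar^3$. The cohomology class $\kappa$ of
its first order term therefore satisfies $[\kappa,\kappa]=0$.

If the complex were formal, the Maurer-Cartan element $\hbar\kappa$ of the
cohomology would give a deformation over $\C[[\hbar]]$ with first order
class $\kappa$. Cohomologous first order terms induce the same Poisson
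brackets. So this deformation would be a quantization of $\varphi$.
\end{proof}

\section{Commuting operators on a surface}
\label{sec:surface}

In this section, we show that the existence of a commuting operator
restricts the regularity of a metric.

\subsection{Metrics and integrals}
We identify a smooth Riemannian metric on a surface $M$ with the function
$H(q,\xi)=|\xi|^2$. An \emph{integral} is a function $K$ on $T^*M$,
homogeneous and polynomial in $\xi$, with $\{H,K\}=0$. Its restriction to
$T_q^*M$ is denoted by $K_q$. A unit covector at $q$ is \emph{critical for
$K$} if it is a critical point of $K_q$ on the unit circle.

In an isothermal chart, $H=h\cdot(p_x^2+p_y^2)$. The metric is
\emph{analytic} near $q$ if $h$ is real analytic there; this does not
depend on the isothermal chart. It is \emph{Liouville} near $q$ if
$1/h=\alpha(x)+\beta(y)$ in some isothermal chart. In that case
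$Q=p_x^2-\alpha H$ is a quadratic integral.

\begin{theorem}
\label{thm:analytic}
Let $P$ be a differential operator with symbol $H$, and let $D$ be a
differential operator with symbol $K$ such that $[P,D]=0$. Suppose that
$K_q$ is not invariant under any orthogonal reflection of $T_q^*M$. Then
the metric is analytic near $q$.
\end{theorem}

\begin{theorem}
\label{thm:dichotomy}
Let $M$ be connected, and let $P$ be a differential operator with symbol
$H$. Suppose that some differential operator commutes with $P$ and is not
a polynomial in $P$. Then every nonempty open subset of $M$ contains a
point near which the metric is analytic or Liouville.
\end{theorem}

The proofs follow a lemma on overdetermined systems.

\subsection{Elliptic systems}
Consider smooth functions $u_\nu$ near a point $q\in\R^2$, with integer
weights $w_\nu\ge0$. We say that $\pa^\beta u_\nu$ has \emph{order}
$|\beta|+w_\nu$. Suppose that the $u_\nu$ satisfy finitely many equations
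$E_j=0$, where $E_j$ is a polynomial in derivatives of order at most
$n_j$, with real analytic coefficients. The \emph{symbol} of the system at
$q$ is the matrix
\[
\sigma_{j\nu}(k)=\sum_{|\beta|+w_\nu=n_j}
\frac{\pa E_j}{\pa(\pa^\beta u_\nu)}(q)\,k^\beta .
\]
We write $\dot u_\nu$ for the components of a vector on which it acts. The
system is \emph{elliptic} at $q$ if $\sigma(k)$ is injective for all real
$k\neq0$.

For example, give weight $0$ to $h$ and to the coefficients of $K$. The
symbol of $\{H,K\}=0$ is
\begin{equation}
\label{eq:classical}
(\pa_kH)\,\dot K-(\pa_kK)\,\dot H,\qquad \dot H=\dot h\,(p_x^2+p_y^2),
\end{equation}
where $\pa_k$ is the derivative in the fiber direction $k$. Let $t$ be a
unit covector orthogonal to $k$. Then $\pa_kH(t)=0$, while $\pa_kK(t)=0$
if and only if $t$ is critical for $K$.

\begin{lemma}
\label{lem:elliptic}
If the system is elliptic at $q$, then the $u_\nu$ are real analytic near
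$q$.
\end{lemma}

\begin{proof}
We reduce to the theorem of Petrovsky and Morrey \cite{morrey}: a smooth
solution of a square analytic system of order $m$ is real analytic
wherever the linearization along it is elliptic.

The maximal minors of $\sigma$ are homogeneous and have no common real
zero $k\ne0$. Multiply each by its conjugate and by a suitable power of
$|k|^2$, and add. This gives a homogeneous polynomial $\Pi(k)$ of degree
$m>0$, positive for real $k\ne0$. By Cramer's rule,
$\Pi\cdot\mathrm{Id}=\tau\sigma$, with $\tau_{\nu j}$ homogeneous of degree
$m+w_\nu-n_j$.

Choose $N$ at least as large as all $n_j$ and $w_\nu$. Let $J$ be the
vector of all derivatives of order at most $N$. A derivative of order at
most $N+i$ is a derivative of a component of $J$, taken at most $i$ times.
If $J_a=\pa^\beta u_\nu$ has order $N$, then the equation
$\sum_j\pa^\beta\tau_{\nu j}(\pa)E_j=0$ can be written as
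\[
\Pi(\pa)J_a+\sum_{b,\,|\gamma|=m}c_{ab\gamma}\,\pa^\gamma J_b
=\text{(terms with fewer than $m$ derivatives of $J$)}.
\]
Here the $c_{ab\gamma}$ are analytic functions of the point and of $J$, and
they vanish at $q$. If $J_a$ has order less than $N$, then it satisfies such
an equation trivially, with $c_{ab\gamma}=0$. So $J$ solves a square
analytic system with principal symbol $\Pi\cdot\mathrm{Id}$ at $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:analytic}]
Work in an isothermal chart. Conjugating $P$ by $e^\phi$ adds
$h(\phi_x+i\phi_y)$ to the coefficient of $\pa_x-i\pa_y$. By solving a
$\bar\pa$-equation near $q$ and conjugating both operators, we may assume
that
\[
P=h(\pa_x^2+\pa_y^2)+A(\pa_x+i\pa_y)+U .
\]
Let $n$ be the order of $D$. Give $h,A,U$ the weights $0,1,2$, and give the
coefficient of an $l$-th derivative in $D$ the weight $n-l$.

The coefficient of an $l$-th derivative in $[P,D]$ is a sum of products of
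a derivative of a coefficient of $P$ and a derivative of a coefficient of
$D$. The orders of the two factors add up to $n+2-l\ge1$, which we take as
the order of this equation. In a term that contributes to the symbol, one
factor has order $0$, so it is an undifferentiated top coefficient. The
symbol is therefore obtained by linearizing $[P,D]$ at the constant
coefficient operators $H_q(\pa)$ and $K_q(\pa)$, in the direction of
operators $e^{k\cdot(x,y)}\dot P(\pa)$ and $e^{k\cdot(x,y)}\dot D(\pa)$.
Its kernel is given by the polynomial identity
\begin{equation}
\label{eq:quantum}
\bigl(H_q(\xi+k)-H_q(\xi)\bigr)\,\dot D(\xi)
=\bigl(K_q(\xi+k)-K_q(\xi)\bigr)\,\dot P(\xi),
\end{equation}
where $\dot P=\dot h\,(p_x^2+p_y^2)+\dot A\,(p_x+ip_y)+\dot U$.

Let $k\ne0$ be real. The polynomial $\ell=H_q(\xi+k)-H_q(\xi)$ has degree
$1$ and vanishes at $\xi=t-k/2$ for all $t\perp k$. If $\ell$ divided
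$K_q(\xi+k)-K_q(\xi)$, we would have $K_q(t+k/2)=K_q(t-k/2)$ for all
$t\perp k$. By homogeneity, $K_q$ would be invariant under the reflection
that reverses $k$. This is excluded, so \eqref{eq:quantum} shows that
$\ell$ divides $\dot P$.

The linear part of $\ell$ is real and nonzero. It divides neither
$p_x^2+p_y^2$ nor $p_x+ip_y$. Hence, successively, $\dot h=0$, $\dot A=0$
and $\dot U=0$. Then $\dot D=0$ as well. The system is elliptic, and Lemma
\ref{lem:elliptic} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dichotomy}]
An integral that vanishes over a nonempty open set vanishes identically.
Indeed, at a point in the closure of this set, or near it, the geodesics
that reach the set fill an open cone of directions. The polynomial vanishes
on this cone, and $M$ is connected.

Choose $D$ of minimal order $n$ among the operators that commute with $P$
and are not polynomials in $P$. Its symbol $K$ is an integral. Suppose that
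$K$ is constant on each unit circle over some open set. For odd $n$ it then
vanishes there. For even $n$ it is a function times $H^{n/2}$, and the
function is locally constant because $\{H,K\}=0$. So either $K=0$ or
$K=\gamma H^{n/2}$ on all of $M$, which contradicts minimality.

Now let $W$ be an open set on which the metric is nowhere analytic. By
Theorem \ref{thm:analytic}, each $K_q$ with $q\in W$ is invariant under a
reflection. Replace $K$ by its real or imaginary part and shrink $W$, so
that some Fourier coefficient of positive index of $K$ on the unit circle
vanishes nowhere on $W$. The argument of this coefficient confines the
reflection to finitely many smooth fields of reflections. Each of them
preserves $K$ over a closed subset of $W$, and one of these subsets has
an interior point.

On a smaller open set we can thus choose coordinates in which
$H=ap_x^2+bp_y^2$ and $K$ is even in $p_x$. Take a unit covector with
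$p_xp_y\ne0$ that is not critical for $K$. Near it, the level sets
$\{H=1,\ K=c\}$ are Lagrangian. They are the graphs of closed forms
$p_x\,dx+p_y\,dy$ depending smoothly on $c$. By symmetry, the forms
$-p_x\,dx+p_y\,dy$ are closed too. Hence $p_x=p_x(x,c)$ and $p_y=p_y(y,c)$.

Differentiating $ap_x^2+bp_y^2=1$ with respect to $c$ gives
\[
a/b=-\pa_c(p_y^2)/\pa_c(p_x^2),
\]
where both derivatives are nonzero. So $a/b$ is a function of $x$ times a
function of $y$. After reparametrizing $x$ and $y$ separately, we have
$a=b$. Then $1/a=p_x(x,c)^2+p_y(y,c)^2$ for any fixed $c$, and the metric
is Liouville.
\end{proof}

\section{A geodesic flow on the sphere}
\label{sec:sphere}

In this section, we apply Section \ref{sec:surface} to perturbations of
the round metric.

\subsection{Background}
Kiyohara \cite{kiyohara} constructed smooth perturbations of the round
sphere that have integrals of any prescribed degree greater than $2$. Our
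metrics are of this kind, and part (i) below is his result. We give a
self-contained construction because we need explicit control of the
integral. The role of critical values as Riemann invariants is explained
in \cite{bm}. The idea of playing analyticity against Kiyohara's metrics
appears in Matveev's work on classical superintegrability \cite{matveev}.

\begin{theorem}
\label{thm:sphere}
Every $C^\infty$-neighborhood of the round metric on $S^2$ contains a
metric $H$ with the following properties.
\begin{enumerate}
\item[(i)] There is a real integral $K$ of degree $3$ such that $(H,K)$ is
an integrable system on $T^*S^2$. Its level sets are compact.
\item[(ii)] If $P$ is any differential operator with symbol $H$, then every
differential operator commuting with $P$ is a polynomial in $P$.
\item[(iii)] There is a nonempty open set $W\subset S^2$ such that $(H,K)$
is not quantizable near any point $(q,0)$ with $q\in W$.
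\end{enumerate}
\end{theorem}

The proof occupies the rest of the section.

\subsection{The round sphere}
Let $x_1,x_2,x_3$ be the standard coordinates on the unit sphere, and
$H_\circ$ its metric. For $i=1,2$, let $s_i=\arccos x_i$ be the distance
from the basis vector $e_i$, and let $L_i$ be the symbol of the rotation
field $e_i\times x$. Put $K_\circ=-L_1^2L_2$.

On the hemisphere $x_3>0$, the $s_i$ are coordinates. For
$\xi=p_1ds_1+p_2ds_2$ we have $L_1=x_3p_2/\sin s_2$ and
$L_2=-x_3p_1/\sin s_1$. So $H_\circ$ and $K_\circ$ are given by
\begin{equation}
\label{eq:HK}
p_1^2+2c\,p_1p_2+p_2^2\qquad\text{and}\qquad \rho\,p_1p_2^2 ,
\end{equation}
where
\[
c=-\cot s_1\cot s_2,\qquad \rho=\frac{x_3^3}{\sin s_1\sin^2s_2}.
\]
The area element of a cotangent plane is
$d\xi=x_3\,dp_1dp_2/(\sin s_1\sin s_2)$. Put $\lambda=\log\rho$.

Keep the functions $c$ and $\rho$, but replace $ds_1,ds_2$ by any closed
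coframe $\eta_1,\eta_2$, writing $\xi=p_1\eta_1+p_2\eta_2$. Let subscripts
on $c$ and $\lambda$ denote derivatives along the dual frame. The Poisson
bracket of the two functions \eqref{eq:HK} is
\[
2\rho p_1p_2^2\,\bigl((\lambda_1+c\lambda_2-2c_2)\,p_1
+(c\lambda_1+\lambda_2-c_1)\,p_2\bigr).
\]
It vanishes if and only if
\begin{equation}
\label{eq:linear}
d\lambda\wedge(\eta_2-c\eta_1)+2\,dc\wedge\eta_1=0,\qquad
d\lambda\wedge(\eta_1-c\eta_2)+dc\wedge\eta_2=0 .
\end{equation}
These equations are \emph{linear} in $(\eta_1,\eta_2)$, and $(ds_1,ds_2)$
is a solution.

With $s_i=\pi/2+\epsilon_i$, we have $c=-\epsilon_1\epsilon_2+\cdots$ and
$\lambda=-\epsilon_1^2-\epsilon_2^2/2+\cdots$. We can therefore fix a small
disc $W$, with closure in the open hemisphere, on which
\begin{equation}
\label{eq:W}
c\ne0,\qquad dc\wedge d\rho\ne0 .
\end{equation}

For any coframe, the cubic in \eqref{eq:HK} has the following properties
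over $W$. Its two zero lines are spanned by $\eta_1$ and $\eta_2$. They are
distinct and not orthogonal, so \emph{no reflection preserves the cubic}.
It has six critical unit covectors: $\pm\eta_1$, and one in each open
quadrant of the $(p_1,p_2)$-plane. All six are nondegenerate, since the
derivative along the circle is a trigonometric polynomial of degree $3$.
The critical values in the quadrants have the form $\rho\,m(c)$ with
$m\neq0$ smooth, so by \eqref{eq:W} their differentials do not vanish. As
$c\ne0$, the largest of them is attained at only one unit covector. We
denote this largest value by $R$.

\subsection{The perturbation}
Fix $0<a_0<\inf_WR$. Let $\calF$ be the Fr\'echet space of smooth real
functions on $\R$ that vanish on $(-\infty,a_0]$. Fix a smooth function
$\Psi$ that is positive on $(-\infty,1)$ and zero on $[1,\infty)$. For
$\Phi\in\calF$ and $i=1,2$, put
\[
\phi_i(q)=\sin s_i(q)\int_{T_q^*S^2}
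\frac{\Phi(K_\circ)\,\Psi(H_\circ)}{L_i}\,d\xi .
\]
On the support of the integrand, $|L_1|$ and $|L_2|$ are bounded away from
$0$. So the $\phi_i$ are smooth, and they vanish on a fixed neighborhood of
the poles $\pm e_1,\pm e_2$. The reflection $x_3\mapsto-x_3$, followed by
$\xi\mapsto-\xi$, preserves $H_\circ$, $L_1$ and $L_2$. Hence the $\phi_i$
are even in $x_3$.

Away from the equator $x_3=0$, define an endomorphism $S$ of $T^*S^2$ by
$S(ds_i)=d\phi_i$.

\begin{lemma}
\label{lem:metric}
The endomorphism $S$ extends smoothly to $S^2$ and depends continuously on
$\Phi$. For $\Phi$ near $0$, the functions
\[
H=H_\circ\circ(1+S)^{-1},\qquad K=K_\circ\circ(1+S)^{-1}
\]
form an integrable system.
\end{lemma}

\begin{proof}
Near the poles, $S=0$. On an arc of the equator between consecutive poles,
put $\varepsilon=-\operatorname{sgn}(x_1x_2)$. Along this arc,
$s_2-\varepsilon s_1$ is constant and $L_2/\sin s_2=\varepsilon L_1/\sin
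s_1$. So $\phi_2-\varepsilon\phi_1$ vanishes on it. Both differences are even
in $x_3$. Near the arc we therefore have
\[
s_2-\varepsilon s_1=\mathrm{const}+x_3^2u,\qquad
\phi_2-\varepsilon\phi_1=x_3^2\tilde u
\]
with $u,\tilde u$ smooth. Here $u\ne0$, because $ds_1\wedge ds_2$ vanishes
exactly to first order on the arc. The endomorphism $S$ maps the smooth
coframe $ds_1$, $2u\,dx_3+x_3du$ to the smooth forms $d\phi_1$,
$2\tilde u\,dx_3+x_3d\tilde u$. This proves the first claim.

On the upper hemisphere, $H$ and $K$ are given by \eqref{eq:HK} in the
coframe $\eta_i=d(s_i+\phi_i)$. By linearity, it suffices to check
\eqref{eq:linear} for $(d\phi_1,d\phi_2)$. With $\Phi$ and $\Psi$ evaluated
on the expressions \eqref{eq:HK}, we have
\[
\phi_1=\iint\Phi\Psi\,\frac{dp_1dp_2}{p_2},\qquad
\phi_2=-\iint\Phi\Psi\,\frac{dp_1dp_2}{p_1}.
\]
These are functions of $(\lambda,c)$, and for such functions
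\eqref{eq:linear} follows from
\begin{equation}
\label{eq:hodograph}
\pa_c\phi_2-c\,\pa_c\phi_1=2\,\pa_\lambda\phi_1,\qquad
\pa_c\phi_1-c\,\pa_c\phi_2=\pa_\lambda\phi_2 .
\end{equation}
Write $\langle\psi\rangle=2\iint\Phi\Psi'\psi\,dp_1dp_2$. Then
$\pa_c\phi_1=\langle p_1\rangle$ and $\pa_c\phi_2=-\langle p_2\rangle$. Since
$\pa_\lambda\Phi=p_1\pa_{p_1}\Phi=\frac12p_2\pa_{p_2}\Phi$, integration by
parts gives
\[
2\,\pa_\lambda\phi_1=-\langle cp_1+p_2\rangle,\qquad
\pa_\lambda\phi_2=\langle p_1+cp_2\rangle .
\]
This proves \eqref{eq:hodograph}. By symmetry and continuity, $\{H,K\}=0$
everywhere. Finally, $K$ is odd, and nonzero on the fibers away from the
poles, so $dH\wedge dK\ne0$ on a dense set.
\end{proof}

\begin{lemma}
\label{lem:nonanalytic}
There are $\Phi\in\calF$ arbitrarily close to $0$ for which the metric $H$
is not analytic near any point of $W$.
\end{lemma}

\begin{proof}
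Let $q\in W$. The $\Phi$ for which $\phi_1$ is real analytic near $q$, on
the round sphere, form a linear subspace of $\calF$. This subspace is
proper. Indeed, let $\Phi$ vanish on $(-\infty,R(q)]$ and be positive
elsewhere. Then $\phi_1=0$ where $R\le R(q)$. At nearby points where
$R>R(q)$, the integrand is supported near the unique maximum of $K_\circ$ on
the unit circle. There $L_1$ has constant sign, so $\phi_1\ne0$. Since
$dR\ne0$, the function $\phi_1$ is not analytic near $q$.

The subspace is the union, over $n\ge1$, of the closed sets defined by
$|\pa^\alpha\phi_1|\le n^{|\alpha|+1}\alpha!$ for all $\alpha$ on a coordinate
disc of radius $1/n$ about $q$. These sets have empty interior. Apply Baire's
theorem, letting $q$ run through a countable dense subset of $W$. For a dense
set of $\Phi$, the function $\phi_1$ is nowhere analytic on $W$.

Take such a $\Phi$ near $0$, and suppose that $H$ is analytic near $q\in W$.
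Work in an isothermal chart. With $h$ as a given analytic coefficient, the
equation $\{H,K\}=0$ for $K$ is elliptic by \eqref{eq:classical}, so $K$ is
analytic. So are its double and its simple zero line, and hence the unit
covectors $\eta_1$ and $\eta_2$. Therefore $c=\langle\eta_1,\eta_2\rangle$,
$\rho=K(\eta_1+\eta_2)$, and the primitive $s_1+\phi_1$ of $\eta_1$ are
analytic. By \eqref{eq:W}, $s_1+\phi_1$ is an analytic function of
$(c,\rho)$. But $(c,\rho)$ are analytic coordinates on the round sphere, so
$\phi_1$ is analytic there. This is a contradiction.
\end{proof}

From now on, we fix such a $\Phi$. By Lemma \ref{lem:elliptic}, a system
satisfied by $h$ and further unknowns cannot be elliptic at any point of
$W$.

\begin{lemma}
\label{lem:liouville}
The metric $H$ is not Liouville near any point of $W$.
\end{lemma}

\begin{proof}
Suppose that it is, and let $Q$ be the quadratic integral. Write
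$K=\ell_1^2\ell_2$ with linear forms $\ell_i$, one coefficient of $\ell_1$
being normalized to $1$. Consider $\{H,Q\}=\{H,K\}=0$ as a first order system
for $h$, $Q$, $\ell_1$ and $\ell_2$.

Take a vector in the kernel of its symbol at a real $k\ne0$, and let
$t\perp k$ be a unit covector. If $\dot h=0$, then $\dot Q=\dot K=0$ by
\eqref{eq:classical}, and so $\dot\ell_1=\dot\ell_2=0$. Evaluating
\eqref{eq:classical} at $t$ shows that $\dot h=0$ unless $t$ is critical for
both $Q$ and $K$. We also have $\dot h=0$ if $t=\pm\eta_1$. Indeed, $\ell_1$
divides both $\dot K$ and $\pa_kK$. Dividing \eqref{eq:classical} by $\ell_1$
and evaluating at $t$ gives $\ell_1(k)\ell_2(t)\dot H(t)=0$, and the first two
factors are nonzero.

The system is nowhere elliptic. So at each point, one of the four critical
covectors of $K$ other than $\pm\eta_1$ is critical for $Q$. For each of the
four, this is a closed condition, so one of them satisfies it over an open
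set. Let $\Sigma$ be the graph of this covector in the unit cotangent bundle.

On the unit cotangent bundle, let $\Gamma$ be the geodesic vector field and
$V$ the generator of rotations of the fibers. The fields $\Gamma$, $V$,
$[V,\Gamma]$ form a frame. Along $\Sigma$, both $dK$ and $dQ$ annihilate
$\Gamma$ and $V$, so $dK\wedge dQ=0$ there. Also $dK\ne0$ along $\Sigma$,
because the critical value has nonzero differential. Hence
\[
\Gamma(VK)=-[V,\Gamma]K\ne0\qquad\text{along }\Sigma,
\]
so $\Gamma$ is transverse to $\Sigma$. The form $dK\wedge dQ$ is invariant
under the geodesic flow, so it vanishes near $\Sigma$. Thus $Q=\psi(K)$ near a
point $t\in\Sigma$, for a smooth function $\psi$.

On the circle through $t$, with the angle $\vartheta$ measured from $t$, we have
$Q=Q_0+Q_1\cos2\vartheta$ with $Q_1\ne0$. As $V^2Q=\psi'(K)V^2K$ at $t$, we get
$\psi'\ne0$ there. So $K$ is even in $\vartheta$ near $0$, and hence for all
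$\vartheta$. This is impossible, since no reflection preserves $K_q$.
\end{proof}

The last lemma is needed only for part (iii), where a correction of order
$\hbar$ could act as a potential.

\begin{lemma}
\label{lem:potential}
On an open subset of $W$, let $w$ be a function and $B$ the symbol of a
complex vector field, such that
\begin{equation}
\label{eq:potential}
\{H,B\}+\{w,K\}=0,\qquad \{B,w\}=0 .
\end{equation}
Then $w$ is locally constant and $B=0$.
\end{lemma}

\begin{proof}
Suppose that $dw\ne0$ on some open set. If $B$ vanished on an open subset of
it, then $K_q$ would be constant in the direction of the real and imaginary
parts of $dw$. It would be the cube of a linear form, which it is not. So we
may assume that $B\ne0$ as well.

Consider the first order system for $h,K,w,B$ formed by \eqref{eq:potential}
and $\{H,K\}=0$. The kernel of its symbol is defined by the vanishing of
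\eqref{eq:classical} and by
\[
(\pa_kH)\dot B-B(k)\dot H-(\pa_kK)\dot w=0,\qquad B(k)\dot w=0 .
\]
Evaluate at a unit covector $t\perp k$. If $B(k)\ne0$, or if $t$ is not critical
for $K$, we get $\dot h=\dot w=0$, and then $\dot B=\dot K=0$. The system is
nowhere elliptic. So, on a smaller open set, $B$ is a multiple of the vector
dual to one of the six smooth fields $t$ of critical covectors.

Complete $t$ to an orthonormal coframe $t,n$, and write $\xi=at+bn$. Subscripts
$t$ and $n$ denote derivatives along the dual frame. Then
\[
B=\beta a,\qquad K=K_0a^3+K_2ab^2+K_3b^3,\qquad
\beta\ne0,\quad w_t=0,\quad w_n\ne0 .
\]
Since $\{H,a^2+b^2\}=0$, there are functions $\kappa_1,\kappa_2$ with
\[
\tfrac12\{H,a\}=(\kappa_1a+\kappa_2b)\,b,\qquad
\tfrac12\{H,b\}=-(\kappa_1a+\kappa_2b)\,a .
\]
The first equation in \eqref{eq:potential} reads $\{H,B\}=w_n\pa_bK$, that is,
\begin{equation}
\label{eq:B}
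\beta_t=0,\qquad \beta_n+\kappa_1\beta=w_nK_2,\qquad
2\kappa_2\beta=3w_nK_3 .
\end{equation}
The coefficients of $a^4$, $a^3b$ and $a^2b^2$ in $\{H,K\}=0$ give
\begin{equation}
\label{eq:K}
\begin{gathered}
(K_0)_t=0,\qquad (K_0)_n+\kappa_1(3K_0-2K_2)=0,\\
(K_2)_t+\kappa_2(3K_0-2K_2)-3\kappa_1K_3=0 .
\end{gathered}
\end{equation}
Let $s$ be a local real coordinate with $s_t=0$. Then $w$, $\beta$ and $K_0$ are
functions of $s$. Eliminating $\kappa_1$ from the second equations in
\eqref{eq:B} and \eqref{eq:K}, we find
\[
\beta K_0'+(w'K_2-\beta')(3K_0-2K_2)=0 .
\]
This is a quadratic equation for $K_2$, with leading coefficient $-2w'\neq0$
and with coefficients depending only on $s$. So $K_2$ is a function of $s$.

Suppose that $t\ne\pm\eta_1$, so that $K_0\ne0$. As $K$ has a repeated factor,
$4K_2^3+27K_0K_3^2=0$. Hence $K_3$ is a function of $s$ too. The polynomial $K_q$,
taken up to isometry, determines $c^2$ and $\rho$. These are therefore functions
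of $s$, contrary to \eqref{eq:W}.

Suppose that $t=\pm\eta_1$, so that $K_0=0$ and $K_2\ne0$. Then \eqref{eq:K}
gives $\kappa_1=\kappa_2=0$, and \eqref{eq:B} gives $K_3=0$. So $K=K_2ab^2$ is
invariant under a reflection, which is again impossible.

Thus $w$ is locally constant, and the real and imaginary parts of $B$ are Killing
fields. Near a point where a Killing field is nonzero, there is an isothermal
chart with $h=h(x)$, so the metric is Liouville. By Lemma \ref{lem:liouville},
$B=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
Choose $\Phi$ as in Lemma \ref{lem:nonanalytic}, so close to $0$ that $H$ lies in
the given neighborhood. Part (i) is Lemma \ref{lem:metric}; the level sets are
compact because $H$ is proper. Part (ii) follows from Theorem
\ref{thm:dichotomy} and Lemmas \ref{lem:nonanalytic} and \ref{lem:liouville}.

For (iii), suppose that $(H,K)$ is quantizable near $(q,0)$ with $q\in W$. Take
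the operators of Lemma \ref{lem:operators} on a disc in $W$. Then $F_1=w$ and
$G_1$ are functions, and $F_2$ has symbol $H$. The operator $G_2$ has order at
most $1$, and we let $B$ be the symbol of its first order part. The operator
$G_3$ has symbol $K$.

For $n=3$, equation \eqref{eq:weights} reads $[w,G_2]+[F_2,G_1]=0$. Its first
order part shows that $G_1$ is constant, and then $\{B,w\}=0$. For $n=4$ it reads
\[
[w,G_3]+[F_2,G_2]=0,
\]
and the second order part is $\{w,K\}+\{H,B\}=0$. By Lemma \ref{lem:potential},
$w$ is constant and $B=0$. So $G_2$ is a function commuting with $F_2$, and it is
constant too.

For $n=5$, equation \eqref{eq:weights} now reads $[F_2,G_3]=0$. No reflection
preserves $K_q$, so the metric is analytic near $q$ by Theorem
\ref{thm:analytic}. This contradicts the choice of $\Phi$.
\end{proof}

\end{document}
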